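\documentclass[aip,jmp,preprint]{revtex4-1}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\oT}{\overline T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\med}{med}

\begin{document}
\title{Sharp Tunneling Times in a System with Correlated Pure Point Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
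We determine the time scale of resonant tunneling for a spin-$\frac12$ particle in an Anderson potential on $\Z^d$ whose spin can flip only near the origin. In any compact interval of localization, all but finitely many eigenstates undergo Rabi oscillations. A state of energy $E$ centered at $x$ flips in time $\exp(2\cL_E(x)+O(|x|^{1/2+\epsilon}))$, where $\cL_E$ is a non-random norm. The proof shows that, in every dimension, the Green's function and all localized eigenfunctions of the Anderson model decay at the exact rate $\cL_E$. The energies covered include those of all exponentially decaying eigenfunctions.
\end{abstract}

\maketitle

\section{Introduction}

Disorder suppresses transport because distant regions of a random medium are seldom in resonance. This protection is lost when a symmetry makes the potential energy identical at two distant points of configuration space, as happens for distinguishable particles in a common random potential.\cite{AW09} A localized state may then tunnel from one point to the other. One would like to know which states do so, and how long they take.

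Mavi and Schenker\cite{MS} isolated this effect in a one-particle model. A spin-$\frac12$ particle moves on $\Z^d$ under the Anderson Hamiltonian $H$, which ignores the spin, and an additional term flips the spin near the origin. For weak hopping they constructed localized states, with centers $x\to\infty$, whose spin oscillates forever with period at least $\e^{\epsilon|x|}$. Their states come from a sparse sequence of boxes. The constant $\epsilon$ is not identified, and the period is not bounded from above. Here we treat all but finitely many states, throughout the regime of exponential localization, and find the exact exponential order of the period.

To first order in the coupling, the flip term splits the level of an eigenfunction $\psi$ of $H$ by a multiple of $|\psi(0)|^2$. The flip time is thus set by the far tail of $\psi$ at one prescribed site. Localization theory bounds this tail from above, and we need matching bounds from both sides. For $d\ge2$ there is no transfer matrix to supply them. Moreover, inside the spectrum the paths contributing to the Green's function $G$ carry both signs and might cancel.

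Our starting point is the identity
\[
\frac{G(x,u)G(u,y)}{G(x,y)}=-\frac{\partial}{\partial V_u}\log G(x,y).
\]
Since $G(x,y)$ is a fractional linear function of the potential $V_u$, the right side is rarely large. Hence $-\log|G|$ satisfies the triangle inequality up to errors of order one. We show that it behaves like a first-passage time, and the norm $\cL_E$ is its time constant.

\subsection{Relation to earlier work}

In one dimension, eigenfunctions are known to decay at the rate given by the Lyapunov exponent.\cite{Carmona,CS} For strips, Goldsheid and Sodin\cite{GS} proved lower bounds on eigenfunctions and obtained the sharp rate along a subsequence. On $\Z^d$, Zerner\cite{Zerner} constructed a Lyapunov norm for nonnegative potentials, that is, for energies at or below the bottom of the spectrum. Concentration estimates in that setting can be found in ref.~\onlinecite{Kubota}. Those arguments use the positivity of the random walk representation. Inside the spectrum, an analogy with directed polymers is supported by numerical work,\cite{SOP,Izem} but we know of no earlier proof that a decay rate exists for $d\ge2$.

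Several of our tools are borrowed. The fractional linear dependence on $V_u$ underlies the upper bounds of Aizenman and Molchanov,\cite{AM} and we use it for lower bounds. We pass from fixed energies to eigenvalues by spectral averaging, following Simon and Wolff.\cite{SW} The concentration argument is modeled on those of Kesten\cite{Kesten} and Talagrand\cite{Tal} for first-passage percolation. The estimate of the mean adapts ideas of Alexander\cite{Alex} and Tessera.\cite{Tessera} Germinet and Klein\cite{GK04} characterized the localization regime by slow transport. Our characterization by almost sure exponential decay uses the first step of their bootstrap multiscale analysis\cite{GK01} and a finite-volume criterion in the style of refs.~\onlinecite{ASFH,AENSS}.

\section{Main Results}

Let $d\ge1$ and $\gamma\in\R\setminus\{0\}$, and define $H=\gamma\Delta+V$ on $\ell^2(\Z^d)$, where $(\Delta\psi)(x)=\sum_{y\sim x}\psi(y)$. The $V_x$ are independent with a common bounded density $\rho$. Fix a finitely supported unit vector $\zeta$ and let $D$ be the orthogonal projection onto it. The Hamiltonian of ref.~\onlinecite{MS} is
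\[
\fh_g=H\otimes 1+gD\otimes\sigma^{(1)}\qquad\text{on }\ell^2(\Z^d)\otimes\C^2,
\]
where $\sigma^{(1)}$ exchanges the spin states $\ket{1}$ and $\ket{-1}$. We put $\ket{\phi,i}=\phi\otimes\ket{i}$ and $\ket{\pm}=(\ket1\pm\ket{-1})/\sqrt2$. Where indicated, we also assume
\begin{equation}\label{M}\tag{M}
\E|V_0|^\kappa<\infty\quad\text{for some }\kappa>0 .
\end{equation}
We write $|x|$ for the $\ell^1$ norm, $\jp x=1+|x|$, $B_r(x)=\{u:|u-x|\le r\}$ and $B_r=B_r(0)$. The symbol $\|\cdot\|_p$ denotes the $L^p(\P)$ norm. Constants $C$ are non-random, and constants $C_\omega$ are almost surely finite.

Let $G(x,y;z)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$. At a real energy, $G$ means the boundary value from the upper half plane $\C^+$. The \emph{localization regime} $\cE$ is the open set of $E\in\R$ for which there are $s\in(0,1)$ and $A,\mu>0$ such that
\begin{equation}\label{FM}
\E|G(x,y;z)|^s\le A\,\e^{-s\mu|x-y|}
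\end{equation}
for all $x,y$ and all $z\in\C^+$ near $E$. For small $|\gamma|$, the case considered in ref.~\onlinecite{MS}, one has $\cE=\R$.\cite{AM} Our first result shows that nothing is lost by working in $\cE$.

\begin{theorem}\label{range}
Assume \eqref{M}. With probability one, an eigenfunction of $H$ decays exponentially if and only if its eigenvalue lies in $\cE$.
\end{theorem}

Fix a compact interval $I\subset\cE$ of positive length. By compactness and Jensen's inequality, a single choice of $s,A,\mu$ serves for all $E\in I$. Almost surely $H$ has simple pure point spectrum in $I$ (Proposition~\ref{sule}). Let $(E_j,\psi_j)$ be its normalized eigenpairs there.

Call $x$ a \emph{center} of a unit vector $\psi$ if $|\psi(x)|^2\ge c_d\jp x^{-d-1}$, where $c_d^{-1}=\sum_x\jp x^{-d-1}$. Every unit vector has a center. By Bessel's inequality, $x$ is a center of at most $\jp x^{d+1}/c_d$ members of an orthonormal family. Let $x_j$ be any center of $\psi_j$. By eq.~\eqref{decay} below, it lies within $C_\omega\log(2+|x_j|)$ of the maximum points of $|\psi_j|$.

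\begin{theorem}\label{shape}
Assume \eqref{M}. There are non-random norms $\cL_E$ on $\R^d$, $E\in I$, with the following properties.
\begin{enumerate}
\item For every $\epsilon>0$ and $p<\infty$ there is $C$ such that, for all $E\in I$ and $x\in\Z^d$,
\[
\big\|\log|G(0,x;E)|+\cL_E(x)\big\|_p\le C\jp x^{1/2+\epsilon}.
\]
\item We have $\mu|x|\le\cL_E(x)\le C|x|$, and $\cL_E(x)$ is H\"older continuous in $E$, uniformly for $|x|\le1$.
\item For every $\epsilon>0$, with probability one, for all $j$ and all $u\in\Z^d$,
\begin{equation}\label{efshape}
\big|\log|\psi_j(u)|+\cL_{E_j}(u-x_j)\big|\le C_\omega\jp{x_j}^\epsilon\jp{u-x_j}^{1/2+\epsilon}.
\end{equation}
\end{enumerate}
\end{theorem}

We can now state the main theorem. Put $a_j=\langle\zeta,\psi_j\rangle$.

\begin{theorem}\label{main}
Let $g\ne0$. There are $Q,\nu>0$ such that, with probability one, the following hold for all but finitely many $j$.
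\begin{enumerate}
\item The operator $\fh_g$ has normalized eigenvectors $\Psi_j^\pm$ with distinct eigenvalues $\lambda_j^\pm\in I$. The time $\tau_j=\pi/|\lambda_j^+-\lambda_j^-|$ is at least $\e^{\nu|x_j|}$, and
\begin{equation}\label{doublet}
|x_j|^{-Q}\le\tau_j|a_j|^2\le|x_j|^Q,\qquad
\big\|\Psi_j^\pm-\psi_j\otimes\ket\pm\big\|\le|x_j|^Q\tau_j^{-1/2}.
\end{equation}
Together, these eigenvectors span a subspace of finite codimension in the spectral subspace of $\fh_g$ for $I$.
\item With $\lambda_j=(\lambda_j^++\lambda_j^-)/2$ and $\Omega_j=(\lambda_j^+-\lambda_j^-)/2$,
\begin{equation}\label{rabi}
\sup_{t\in\R}\Big\|\e^{-\im t\fh_g}\ket{\psi_j,1}-\e^{-\im t\lambda_j}\big(\cos(\Omega_jt)\ket{\psi_j,1}-\im\sin(\Omega_jt)\ket{\psi_j,-1}\big)\Big\|\le|x_j|^Q\tau_j^{-1/2}.
\end{equation}
\item If \eqref{M} holds and $\epsilon>0$, then, outside a finite set of $j$ depending on $\epsilon$,
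\begin{equation}\label{time}
\big|\log\tau_j-2\cL_{E_j}(x_j)\big|\le|x_j|^{1/2+\epsilon}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remarks}~
\begin{enumerate}
\item By eq.~\eqref{rabi}, the spin flips at the odd multiples of $\tau_j$ and returns at the even ones. By eqs.~\eqref{rabi} and \eqref{decay}, the particle stays near $x_j$ throughout. Thus parts 1 and 2 contain the main theorem of ref.~\onlinecite{MS}, with no additional hypothesis. If $\rho$ has compact support and $|\gamma|$ is small, $I$ may contain the whole spectrum.
\item At time $t$, the states of energy $E$ that have already flipped are those centered in the convex body $\{2\cL_E(x)\le\log t\}$, up to a boundary layer of width $(\log t)^{1/2+\epsilon}$. The shape does not depend on $g$ or $\zeta$. As $\gamma\to0$, $\cL_E(x)=|x|(\log|\gamma|^{-1}+O(1))$; see the Appendix.
\item For $d=1$ the exponent $1/2$ in eq.~\eqref{time} cannot be lowered (Proposition~\ref{oned}). For $d=2$, numerical work\cite{SOP,Izem} points to fluctuations of order $|x|^{1/3}$, which we do not prove.
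\item The null set must depend on $g$. If $\cE=\R$, our proof shows that $\zeta$ is almost surely cyclic for $H$. Then, for a dense $G_\delta$ set of couplings, $H+gD$ has no eigenvalue in the spectrum of $H$.\cite{DMS,Gordon}
\end{enumerate}
\end{remarks}

Section~\ref{secmain} derives Theorem~\ref{main} from Theorem~\ref{shape} and one further estimate, Lemma~\ref{zeta}. Both are proved in Section~\ref{secshape}. Theorem~\ref{range} is proved in Section~\ref{secrange}. The Appendix treats weak hopping and dimension one.

\section{Proof of the main theorem}\label{secmain}

\subsection{Rank-one perturbations of $H$}

Let $H_g=H+gD$. As observed in ref.~\onlinecite{MS},
\[
\fh_g(\phi\otimes\ket\pm)=(H_{\pm g}\phi)\otimes\ket\pm,
\]
so the task is to compare $H$, $H_g$ and $H_{-g}$. Let $K$ be any of these operators, $G_K$ its Green's function, and $m_x$ its spectral measure for $\delta_x$. For finite $\Lambda\subset\Z^d$, let $G_\Lambda$ be the Green's function of the restriction of $H$ to $\Lambda$. We use four standard facts, all of which can be found in ref.~\onlinecite{AW}.
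\begin{itemize}
\item \emph{A priori bound.} For $0<s<1$ and $z\in\C^+$, the average of $|G_K(x,y;z)|^s$ over $V_x,V_y$ is at most $C_s$, whatever the other potential values. The same holds for $G_\Lambda$.
\item \emph{Spectral averaging.} For a Borel set $S\subset\R$, $\int_\R m_x(S)\,dV_x=|S|$.
\item \emph{Wegner estimate.} $\P(\|G_\Lambda(E)\|>t)\le C|\Lambda|/t$.
\item \emph{Simon--Wolff criterion.}\cite{SW} If $\int(\lambda-E)^{-2}dm_x(\lambda)<\infty$ almost surely for every $x$ and almost every $E\in I$, then almost surely $K$ has pure point spectrum in $I$.
\end{itemize}

The resolvent identity gives $G_{H_g}=G-gGDG+g^2GDG_{H_g}DG$. By H\"older's inequality and the a priori bound, eq.~\eqref{FM} holds for $H_g$ with $s/3$ in place of $s$ and a larger $A$. We may therefore assume that it holds on $I$ for all three operators.

Call $E\in\R$ \emph{regular} for $K$ if all the boundary values $G_K(x,y;E)$ exist and are finite. Boundary values of Borel transforms exist almost everywhere, so by Fubini's theorem almost every $E\in\R$ is almost surely regular.

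In fact \emph{every} $E\in I$ is almost surely regular. Indeed, $\E\|(K-E-\im\eta)^{-1}\delta_x\|^s$ is bounded as $\eta\downarrow0$ by eq.~\eqref{FM}. Monotone convergence gives $\int(\lambda-E)^{-2}dm_x<\infty$ almost surely, and then $(K-E-\im\eta)^{-1}\delta_x$ converges in norm. By Fatou's lemma, eq.~\eqref{FM} holds at $z=E$. By the Simon--Wolff criterion, $K$ has pure point spectrum in $I$.

If $E$ is regular, no $m_x$ has an atom at $E$, so $\eta(K-E-\im\eta)^{-1}\to0$ strongly. Consequently, for $\phi$ in the domain of $K$,
\begin{equation}\label{solve}
(K-E)\phi=c\,\delta_x\quad\Longrightarrow\quad\phi=c\,G_K(\cdot,x;E).
\end{equation}

\subsection{From fixed energies to eigenvalues}

Choose $v_0$ with $\P(|V_0|\le v_0)\ge\frac12$. Let $V'_x$, $x\in\Z^d$, be new independent variables with the law of $V_0$ conditioned on $|V_0|\le v_0$. Let $V^x$ be the potential obtained by replacing $V_x$ with $V_x'$, and let $K^x$, $G_K^x$ be the corresponding operator and Green's function. Then $V^x$ is independent of $V_x$, and its law is at most twice that of $V$.

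\begin{lemma}\label{transfer}
Let $J$ be a compact interval. Let $f_x(E,V)\in[0,\infty]$ be measurable functions with $\sup_x\int_J\E f_x(E,V)\,dE<\infty$. Almost surely, for every normalized eigenpair $(E,\psi)$ of $K$ with $E\in J$ and every center $x$ of $\psi$,
\[
f_x(E,V^x)\le C_\omega\jp x^{2d+2}.
\]
Moreover, $E$ is regular for $K^x$, and $\psi=c\,G_K^x(\cdot,x;E)$ with $0<|c|\le C$.
\end{lemma}

\begin{proof}
We may set $f_x=\infty$ wherever $E$ is not regular, since this does not change the integral. Spectral averaging in $V_x$ gives
\begin{equation}\label{avg}
\E\int_Jf_x(E,V^x)\,dm_x(E)\le2\|\rho\|_\infty\int_J\E f_x(E,V)\,dE.
\end{equation}
Hence $\sum_x\jp x^{-d-1}\int_Jf_x(E,V^x)\,dm_x(E)$ is almost surely finite. The bound follows because $m_x(\{E\})\ge c_d\jp x^{-d-1}$ at a center. In particular $E$ is regular for $K^x$.

Next, $(K^x-E)\psi=c\,\delta_x$ with $c=(V'_x-V_x)\psi(x)$, so eq.~\eqref{solve} applies. The eigenvalue equation gives $|V_x\psi(x)|\le|E|+2d|\gamma|+|g|$, which bounds $c$. Finally $c\neq0$ since $\psi\ne0$.
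\end{proof}

The next proposition contains the usual SULE bound.\cite{DJLS} Its second estimate takes the place of level spacing bounds.

\begin{proposition}\label{sule}
There is $q<\infty$ such that, with $\nu=\mu/2$, the following holds almost surely. For every normalized eigenpair $(E,\psi)$ of $K$ with $E\in I$, every center $x$ of $\psi$, every $u\in\Z^d$ and every $\phi$ in the domain of $K$,
\begin{align}
|\psi(u)|&\le C_\omega\jp x^q\e^{-\nu|u-x|},\label{decay}\\
\dist(\phi,\C\psi)&\le C_\omega\jp x^q\sum_v\jp v^q\,|((K-E)\phi)(v)|,\label{gap}\\
\dist(E,\partial I)&\ge C_\omega^{-1}\jp x^{-q}.\label{edge}
\end{align}
In particular, the eigenvalues of $K$ in $I$ are simple.
\end{proposition}

\begin{proof}
Let $n(u,v)=\min(\jp u,\jp v)$, and apply Lemma~\ref{transfer} to
\[
f_x=\dist(E,\partial I)^{-1/2}+\sum_{u,v}n(u,v)^{-d-1}\e^{s\nu|u-v|}|G_K(u,v;E)|^s.
\]
This gives eq.~\eqref{edge} and
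\[
|G_K^x(u,v;E)|\le C_\omega\jp x^{(2d+2)/s}n(u,v)^{(d+1)/s}\e^{-\nu|u-v|}.
\]
Taking $v=x$ gives eq.~\eqref{decay}.

For eq.~\eqref{gap}, put $\phi'=\phi-\phi(x)\psi/\psi(x)$. Since $\phi'(x)=0$, we have $(K^x-E)\phi'=(K-E)\phi$. The function $G_K^x(\cdot,u;E)$ is in $\ell^2$ and is mapped to $\delta_u$ by $K^x-E$. Hence
\[
\phi'(u)=\big\langle G_K^x(\cdot,u;E),(K-E)\phi\big\rangle .
\]
Summing absolute values over $u$ bounds $\|\phi'\|$ as required.
\end{proof}

\subsection{Tunneling between matched eigenvectors}

\begin{proposition}\label{match}
Let $K_1,K_2\in\{H,H_g,H_{-g}\}$. Almost surely, for every normalized eigenpair $(E,\psi)$ of $K_1$ with $E\in I$ and a center $x$ with $L=|x|$ large enough, there is a normalized eigenpair $(\lambda,\phi)$ of $K_2$ with $\lambda\in I$ and
\begin{equation}\label{close}
\|\phi-\psi\|\le L^{3q+1}\min\big(|\langle\zeta,\psi\rangle|,|\langle\zeta,\phi\rangle|\big).
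\end{equation}
\end{proposition}

\begin{proof}
Write $K_2=K_1+g'D$ and $a=\langle\zeta,\psi\rangle$. Then $(K_2-E)\psi=g'a\zeta$, and $|a|\le C_\omega L^q\e^{-\nu L}$ by eq.~\eqref{decay}. Let $P$ be the spectral projection of $K_2$ for the interval $\{\lambda:|\lambda-E|\le\e^{-\nu L/2}\}$, which lies in $I$ by eq.~\eqref{edge}. We have $\|(1-P)\psi\|\le|g'a|\e^{\nu L/2}$. For large $L$ it follows that
\[
\|P\delta_x\|^2\ge|(P\psi)(x)|^2\ge\tfrac14c_d\jp x^{-d-1}.
\]
On the other hand, the eigenfunctions of $K_2$ that have a center $y$ with $|y-x|>L/2$ contribute at most
\[
C_\omega\sum_{y:|y-x|>L/2}\jp y^{2q+d+1}\e^{-2\nu|x-y|}\le\e^{-\nu L/2}
\]
to $\|P\delta_x\|^2$. So there is an eigenpair $(\lambda,\phi)$ with $|\lambda-E|\le\e^{-\nu L/2}$ and a center within $L/2$ of $x$.

Put $b=\langle\zeta,\phi\rangle$. Then
\[
(K_2-\lambda)\psi=(E-\lambda)\psi+g'a\zeta,\qquad(K_1-E)\phi=(\lambda-E)\phi-g'b\zeta.
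\]
The distances $\dist(\psi,\C\phi)$ and $\dist(\phi,\C\psi)$ both equal $(1-|\langle\phi,\psi\rangle|^2)^{1/2}$. Applying eqs.~\eqref{gap} and \eqref{decay} to each operator, we find
\[
(1-|\langle\phi,\psi\rangle|^2)^{1/2}\le C_\omega L^{3q}\big(|\lambda-E|+\min(|a|,|b|)\big).
\]
The right side is small, so we can choose the phase of $\phi$ to make $\langle\phi,\psi\rangle\ge\frac12$. The identity $(\lambda-E)\langle\phi,\psi\rangle=g'a\bar b$ now gives $|\lambda-E|\le2|g'|\min(|a|,|b|)$. Inserting this in the last display proves eq.~\eqref{close}.
\end{proof}

For a finitely supported vector $\alpha$, write $G(\alpha,y)=\sum_v\overline{\alpha(v)}G(v,y;E)$. The following lemma is proved in Section~\ref{sectri}.

\begin{lemma}\label{zeta}
For each $E\in I$ and $x\in\Z^d$, $G(\zeta,x)\ne0$ almost surely. Under \eqref{M}, $\log|G(\zeta,x)/G(0,x)|$ is bounded in every $L^p(\P)$, $p<\infty$, uniformly in $E$ and $x$.
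\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{transfer} with $f_x=\infty$ if $G(\zeta,x)=0$ and $f_x=0$ otherwise. This shows that $a_j\ne0$ for every $j$.

For all but finitely many $j$, Proposition~\ref{match} matches $\psi_j$ with eigenpairs $(\lambda_j^\pm,\phi_j^\pm)$ of $H_{\pm g}$. Set $\Psi_j^\pm=\phi_j^\pm\otimes\ket\pm$, $b_j^\pm=\langle\zeta,\phi_j^\pm\rangle$ and $L=|x_j|$. Since $|b_j^\pm-a_j|\le\|\phi_j^\pm-\psi_j\|$, eq.~\eqref{close} shows that $|b_j^\pm|$ and $|a_j|$ agree up to a factor $2L^{3q+1}$. Also
\[
(\lambda_j^+-\lambda_j^-)\langle\phi_j^-,\phi_j^+\rangle=2g\,\overline{b_j^-}\,b_j^+,
\]
and $\langle\phi_j^-,\phi_j^+\rangle\to1$. Hence $\lambda_j^+\ne\lambda_j^-$ and, with $Q=6q+3$ and $L$ large,
\[
L^{-Q}\le\tau_j|a_j|^2\le L^Q,\qquad4\|\phi_j^\pm-\psi_j\|\le L^Q\tau_j^{-1/2}.
\]
This gives eq.~\eqref{doublet}, and eq.~\eqref{decay} then gives $\tau_j\ge\e^{\nu L}$.

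Now use Proposition~\ref{match} with $K_1=H_{\pm g}$ and $K_2=H$. All but finitely many normalized eigenfunctions $\phi$ of $H_{\pm g}$ in $I$ lie, up to a phase, within $1/10$ of some $\psi_j$. Orthogonal $\phi$ give different $j$. With finitely many exceptions, $\phi_j^\pm$ is also within $1/10$ of $\psi_j$, so it is not orthogonal to $\phi$. By simplicity it equals $\phi$ up to a phase. This completes part 1.

For part 2, write $\ket{\psi_j,1}=(\psi_j\otimes\ket++\psi_j\otimes\ket-)/\sqrt2$ and note that, for all $t$,
\[
\big\|(\e^{-\im t\fh_g}-\e^{-\im t\lambda_j^\pm})\,\psi_j\otimes\ket\pm\big\|\le2\|\phi_j^\pm-\psi_j\|.
\]
Adding the two terms gives eq.~\eqref{rabi}.

For part 3, apply Lemma~\ref{transfer} with $f_x=|\log|G(\zeta,x)/G(0,x)||^p$ and $p$ large. Together with eq.~\eqref{doublet}, this yields
\begin{equation}\label{taupsi}
\big|\log\tau_j+2\log|\psi_j(0)|\big|\le C_\omega|x_j|^\epsilon
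\end{equation}
for every $\epsilon>0$. Now use eq.~\eqref{efshape} at $u=0$, with a smaller $\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{shape}}\label{secshape}

We suppress the energy and write $T(x,y)=-\log|G(x,y;E)|$. This function is symmetric, and its law is translation invariant. Identities below that involve only finite sums of Green's functions are derived at $z\in\C^+$ and pass to the limit $z\to E$.

\subsection{A triangle inequality}\label{sectri}

In this subsection $E$ is any almost surely regular energy, not necessarily in $I$. Constants are uniform for $E$ in bounded sets.

\begin{lemma}\label{triangle}
For a finitely supported $\alpha$, sites $u,y$ and $t>0$,
\[
\P\big(|G(\alpha,u)G(u,y)|>t\,|G(\alpha,y)|\big)\le8\|\rho\|_\infty/t.
\]
The same holds for $G_\Lambda$.
\end{lemma}

\begin{proof}
Take $z\in\C^+$ first, and fix all potential values except $v=V_u$. By the rank-one perturbation formula, $F(v)=G(\alpha,y;z)$ is a ratio of two polynomials of degree at most one. Its derivative is $F'(v)=-G(\alpha,u;z)G(u,y;z)$. If $F\equiv0$ the event is empty. Otherwise $F'/F$ is a sum of at most two terms $\pm(v-w)^{-1}$ with $w\in\C$. So $|F'|>t|F|$ forces $v$ to be within $2/t$ of one of two points. These $v$ form a set of measure at most $8/t$. Let $z\to E$ and use Fatou's lemma.
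\end{proof}

Let $Z(\alpha,u,y)$ be the least number $Z\ge1$ with $|G(\alpha,u)G(u,y)|\le Z|G(\alpha,y)|$. By the lemma, $\log Z$ has a uniform exponential tail. Taking $\alpha=\delta_x$ gives
\begin{equation}\label{tri}
T(x,y)\le T(x,u)+T(u,y)+\log Z(x,u,y).
\end{equation}

\begin{lemma}\label{moments}
Almost surely $T(x,y)$ is finite. Under \eqref{M}, $\|T(x,y)\|_p\le C_p\jp{x-y}$ for all $p<\infty$.
\end{lemma}

\begin{proof}
The a priori bound controls the negative part of $T$. By eq.~\eqref{tri}, applied along a lattice path, it suffices to bound $T(x,y)$ from above for neighbors $x,y$.

Let $S=B_1(x)\cup B_1(y)$, a set of $4d$ sites, and let $U=1+|V_x-E|+|V_y-E|+2d|\gamma|$. For $W\subset S$ with $x\in W$ and $y\notin W$, take the $(x,y)$ entry of
\[
[H,1_W]=(H-z)\,[1_W,G]\,(H-z).
\]
In the limit $z\to E$ this reads
\[
-\gamma=\sum_{u\in B_1(x),\,v\in B_1(y)}(H-E)(x,u)\,\big(1_W(u)-1_W(v)\big)\,G(u,v)\,(H-E)(v,y).
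\]
The term $(u,v)=(x,y)$ is at most $U^2|G(x,y)|$ in modulus. The coefficients of the other $G(u,v)$ have total modulus at most $2d|\gamma|U$. So either $|G(x,y)|\ge|\gamma|/(2U^2)$, or every such $W$ separates some pair $u,v\in S$ with $|G(u,v)|\ge1/(4dU)$.

In the second case, the graph on $S$ formed by these pairs connects $x$ to $y$, since otherwise we could take $W$ to be the component of $x$. Apply eq.~\eqref{tri} along a connecting path. In both cases we obtain
\begin{equation}\label{nn}
T(x,y)\le\log^+|\gamma|^{-1}+C\log(2U)+4d\max_{u,v,w\in S}\log Z(u,v,w),
\end{equation}
with $C$ depending only on $d$. The right side is finite almost surely, and has all moments under \eqref{M}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{zeta}]
Assume \eqref{M}. For $u$ in a fixed finite set, eq.~\eqref{tri} and Lemma~\ref{moments} show that $T(u,x)-T(0,x)$ is bounded in $L^p$. This bounds $\log|G(\zeta,x)/G(0,x)|$ from above.

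For the lower bound, fix $v\in\supp\zeta$. Since
\[
\overline{\zeta(v)}=\sum_{u\in B_1(v)}G(\zeta,u)(H-E)(u,v),
\]
some $u\in B_1(v)$ satisfies $|G(\zeta,u)|\ge|\zeta(v)|/(|V_v-E|+2d|\gamma|)$. Now use
\[
|G(\zeta,x)|\ge|G(\zeta,u)||G(u,x)|/Z(\zeta,u,x).
\]
The right side is almost surely positive even without \eqref{M}.
\end{proof}

\subsection{Approximate geodesics}

For the rest of this section we assume \eqref{M} and take $E\in I$. Fix $0<\epsilon<1/10$, let $L$ be large, and put $\xi=L^\epsilon$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $C_kL^{-k}$ for every $k$, uniformly in $E$.

Let $\mathcal G_L$ be the event that, for all $u,v,w\in B_{L^2}$,
\begin{equation}\label{good}
T(u,w)\le T(u,v)+T(v,w)+\xi,\qquad\mu|u-v|-\xi\le T(u,v)\le\xi\jp{u-v}.
\end{equation}
It holds w.o.p., by Lemmas~\ref{triangle} and \ref{moments}, eq.~\eqref{FM} and Markov's inequality.

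An \emph{$\ell$-chain} is a sequence of sites $y_0,\dots,y_n$ with $|y_i-y_{i-1}|\le\ell$ for all $i$ and $|y_i-y_k|>\ell$ whenever $|i-k|\ge2$.

\begin{lemma}\label{chain}
Let $|x|=L$ and let $\ell$ be an integer with $\xi^2\le\ell\le L$. On $\mathcal G_L$ there is an $\ell$-chain from $0$ to $x$ in $B_{L^2}$ such that
\[
n\le n_*:=1+\frac{2(T(0,x)+\xi)}{\mu\ell},\qquad\sum_{i=1}^nT(y_{i-1},y_i)\le T(0,x)+5n_*\xi.
\]
\end{lemma}

\begin{proof}
Start at $y_0=0$. If $|y_i-x|\le\ell$, set $y_{i+1}=x$ and stop. Otherwise let $W=B_{\ell-1}(y_i)$. The identity $[1_W,G]=G[H,1_W]G$ gives
\[
|G(y_i,x)|\le|\gamma|\sum|G(y_i,u)||G(v,x)|,
\]
where the sum runs over ordered pairs of neighbors $u,v$ exactly one of which lies in $W$. There are at most $C\ell^d$ pairs, so one of them satisfies $T(y_i,u)+T(v,x)\le T(y_i,x)+\xi$. Set $y_{i+1}=u$. Since $T(u,x)\le T(v,x)+3\xi$ by eq.~\eqref{good},
\begin{equation}\label{step}
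T(y_i,y_{i+1})+T(y_{i+1},x)\le T(y_i,x)+4\xi.
\end{equation}

We have $\ell-1\le|y_{i+1}-y_i|\le\ell$ and $\ell\ge\xi^2$. Thus each such step lowers $T(\cdot,x)$ by at least $\mu\ell/2$. As $T\ge-\xi$, there are at most $n_*-1$ such steps. By induction they stay within distance $C\xi L$ of the origin, so eq.~\eqref{good} applies throughout. Summing eq.~\eqref{step} gives
\[
\sum_i\big(T(y_{i-1},y_i)+\xi\big)\le T(0,x)+5n_*\xi.
\]
Finally, whenever $|y_i-y_k|\le\ell$ with $k\ge i+2$, delete the points between $y_i$ and $y_k$. This does not increase the left side, because $T+\xi$ satisfies the exact triangle inequality. The deletions end with an $\ell$-chain.
\end{proof}

\begin{lemma}\label{local}
Let $1\le\ell\le L$ and $R=\lceil\xi^2\ell\rceil$. W.o.p., for all $u\in B_{L^2/2}$ and $v\in B_\ell(u)$,
\[
\big|T(u,v)+\log|G_{B_R(u)}(u,v)|\big|\le1.
\]
\end{lemma}

\begin{proof}
With $B=B_R(u)$, the resolvent identity gives
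\[
|G(u,v)-G_B(u,v)|\le|\gamma|\sum_{w\in B,\,w'\notin B,\,w\sim w'}|G_B(u,w)||G(w',v)|.
\]
By the Wegner estimate, w.o.p.\ $\|G_B\|\le\e^\xi$ for all these balls. On $\mathcal G_L$ the right side is then at most $CR^d\e^{2\xi-\mu(R-\ell)}$. For large $L$ this is less than $\frac12\e^{-\xi(1+\ell)}\le\frac12|G(u,v)|$.
\end{proof}

\subsection{Concentration}

We use the following form of Talagrand's convex distance inequality (ref.~\onlinecite{Tal}; see also ref.~\onlinecite{Ledoux}, Section 4.2). Let $F$ be a function of finitely many independent variables $\omega_k$. Suppose that for each $\omega$ there are $\alpha_k(\omega)\ge0$ with $\sum_k\alpha_k(\omega)^2\le\Sigma^2$ and
\[
F(\omega')\le F(\omega)+\sum_{k:\,\omega'_k\ne\omega_k}\alpha_k(\omega)\quad\text{for all }\omega'.
\]
Then $\P(|F-\med F|\ge t\Sigma)\le4\e^{-t^2/4}$, where $\med F$ is a median.

Let $\oT(x)=\E T(0,x)$.

\begin{proposition}\label{conc}
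For all $\beta>1/2$ and $p<\infty$, $\|T(0,x)-\oT(x)\|_p\le C\jp x^\beta$.
\end{proposition}

\begin{proof}
Call $\chi$ \emph{admissible} if the assertion holds for every $\beta>\chi$ and every $p$. By Lemma~\ref{moments}, $1$ is admissible. We show that if $\chi\in(1/2,1]$ is admissible, so is
\[
\chi'=\frac{2\chi}{2\chi+1}.
\]
The iterates $1,\frac23,\frac47,\dots$ converge to $\frac12$, so this suffices.

Let $L=|x|$ be large, and set
\[
\ell=\lceil L^{1/(2\chi+1)}\rceil,\qquad R=\lceil\xi^2\ell\rceil,\qquad N=\lfloor\xi^2L/\ell\rfloor,\qquad h=\xi\ell^\chi.
\]
For $|u-v|\le\ell$, let $w(u,v)$ be the point of the interval $[\oT(v-u)-h,\oT(v-u)+h]$ nearest to $-\log|G_{B_R(u)}(u,v)|$. On the null set where this Green's function is undefined, use the midpoint. Then $w(u,v)$ depends only on the potential in $B_R(u)$. Define
\[
F=\min\sum_iw(y_{i-1},y_i),
\]
where the minimum runs over $\ell$-chains from $0$ to $x$ with at most $N$ steps.

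Since $\chi$ is admissible, w.o.p.\ $T(u,v)$ lies in the above interval for all $u\in B_{L^2/2}$ and $v\in B_\ell(u)$. Lemma~\ref{local} then gives $|w-T|\le1$ for these pairs. On $\mathcal G_L$ we have $n_*\le N$. Lemma~\ref{chain} therefore bounds $F$ from above, and the triangle inequality in eq.~\eqref{good} bounds it from below. We obtain
\begin{equation}\label{FT}
|F-T(0,x)|\le6N\xi\quad\text{w.o.p.}
\end{equation}

Tile $\Z^d$ by cubes of side $R$, and let $\omega_k$ be the potential in the $k$th cube. Given $\omega$, choose a minimizing chain. Let $n_k$ be the number of $i$ for which $B_R(y_{i-1})$ meets the $k$th cube. Then $\sum_kn_k\le3^dN$. Chain points whose indices have the same parity are more than $\ell$ apart, so $n_k\le C(R/\ell)^d\le C\xi^{2d}$.

Each weight varies by at most $2h$. Evaluating the same chain in $\omega'$ shows that Talagrand's hypothesis holds with $\alpha_k=2hn_k$ and $\Sigma=Ch\xi^d\sqrt N$. Taking $t=\xi$ and using eq.~\eqref{FT}, we find that w.o.p.
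\[
|T(0,x)-\med F|\le C\xi^{d+3}\big(L/\ell+\ell^{\chi-1/2}L^{1/2}\big)\le C\xi^{d+3}L^{\chi'}.
\]
Both $|\med F|$ and $\|T(0,x)\|_{2p}$ are polynomially bounded in $L$. By the Cauchy--Schwarz inequality, the same estimate therefore holds in $L^p$. Replacing $\med F$ by the mean costs a factor of two. Since $\epsilon$ is arbitrarily small, $\chi'$ is admissible.
\end{proof}

\subsection{The norm and the rate of convergence}

By eq.~\eqref{tri}, there is $c_0$, depending only on $\rho$, such that $M=\oT+c_0$ is subadditive on $\Z^d$. It is also even. Jensen's inequality, eq.~\eqref{FM} and Lemma~\ref{moments} give $\mu|x|-C\le M(x)\le C\jp x$. Therefore
\[
\cL_E(x):=\lim_{n\to\infty}\frac{M(nx)}n=\inf_{n\ge1}\frac{M(nx)}n
\]
exists. It extends by homogeneity and continuity to a norm on $\R^d$ with $\mu|x|\le\cL_E(x)\le C|x|$. Part 1 of Theorem~\ref{shape} follows from Proposition~\ref{conc} and the next result.

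\begin{proposition}
For $1/2<\beta<1$, $0\le M(x)-\cL_E(x)\le C\jp x^\beta$.
\end{proposition}

\begin{proof}
Let $L=|x|$ be large. By Proposition~\ref{conc}, w.o.p.\ $|T(u,v)-\oT(v-u)|\le L^\beta$ for all $u,v\in B_{L^2}$ with $|u-v|\le L$. Choose one potential with this property that also lies in $\mathcal G_L$, and apply Lemma~\ref{chain} with $\ell=\lfloor L/2\rfloor$. Now $T(0,x)\le CL$, so $n_*\le C$. The increments $z_i$ of the chain give a deterministic decomposition
\begin{equation}\label{split}
x=\sum_iz_i,\qquad|z_i|\le|x|/2,\qquad\sum_iM(z_i)\le M(x)+C|x|^\beta.
\end{equation}

For $r\ge1$, define
\[
\cL^{r}(x)=\min\Big\{\sum_it_iM(z_i):\ t_i\ge0,\ z_i\in B_r\setminus\{0\},\ \sum_it_iz_i=x\Big\}.
\]
This is a sublinear function of $x$. Since $M(y)\ge\mu|y|$, eq.~\eqref{split} gives $\cL^r(y)\le(1+Cr^{\beta-1})M(y)$ for $0<|y|\le2r$ and $r$ large. Hence $\cL^r\le(1+Cr^{\beta-1})\cL^{2r}$. Also $\cL^{r'}(x)\le M(nx)/n$ whenever $r'\ge n|x|$. Iterating over the scales $2^kr$, we get
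\begin{equation}\label{Lr}
\cL^r(x)\le(1+Cr^{\beta-1})\cL_E(x),\qquad x\in\Z^d.
\end{equation}

Take $r=|x|/(2d)$. The linear program defining $\cL^r(x)$ has a minimizer with at most $d$ nonzero $t_i$. Let $\{t_i\}$ denote their fractional parts, and put $x'=\sum_i\{t_i\}z_i$. Then $x'\in\Z^d$ and $|x'|\le|x|/2$. Subadditivity gives
\[
M(x)\le\sum_i\lfloor t_i\rfloor M(z_i)+M(x'),\qquad\cL_E(x')\le\sum_i\{t_i\}M(z_i).
\]
Adding these and using eq.~\eqref{Lr}, we find
\[
M(x)-\cL_E(x)\le M(x')-\cL_E(x')+C|x|^\beta.
\]
Iterate until $x'$ is bounded. The errors form a geometric series.
\end{proof}

\subsection{Continuity in energy and decay of eigenfunctions}

To finish part 2, let $|x|\le L$ and $\Lambda=B_{\lceil\xi^2L\rceil}$, and put $t=32\|\rho\|_\infty|\Lambda|^2$. By Lemma~\ref{triangle}, with probability at least $3/4$,
\[
|G_\Lambda(u,v;E)G_\Lambda(v,x;E)|\le t|G_\Lambda(u,x;E)|\quad\text{for all }u,v\in\Lambda.
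\]
On this event, induction gives $|(G_\Lambda(E)^{k+1})(u,x)|\le(t|\Lambda|)^k|G_\Lambda(u,x;E)|$. Suppose $E'\in I$ and $|E-E'|\le cL^{-6d}$, with $c$ so small that $|E-E'|\,t|\Lambda|\le1/3$. The Neumann series for $G_\Lambda(E')\delta_x$ then converges, and
\[
|G_\Lambda(0,x;E')-G_\Lambda(0,x;E)|\le\tfrac12|G_\Lambda(0,x;E)|.
\]
By Lemma~\ref{local}, the values of $T(0,x)$ at $E$ and $E'$ differ by at most $3$ with probability at least $1/2$. Part 1 now gives $|\cL_E(x)-\cL_{E'}(x)|\le CL^{3/4}$. By scaling and rounding to the lattice, $|\cL_E-\cL_{E'}|\le CL^{-1/4}$ on the unit ball of $\R^d$. This proves H\"older continuity.

For part 3, let $p=(2d+2)/\epsilon$ and apply Lemma~\ref{transfer} to
\[
f_x=\sum_u\jp{u-x}^{-d-1}\left(\frac{|T(u,x)-\cL_E(u-x)|}{\jp{u-x}^{(1+\epsilon)/2}}\right)^p.
\]
Its expectation is bounded by part 1. Write $T^x$ for $T$ computed with $V^x$. At $x=x_j$ and $E=E_j$ we obtain
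\[
|T^x(u,x)-\cL_E(u-x)|\le C_\omega\jp x^\epsilon\jp{u-x}^{1/2+\epsilon}\quad\text{for all }u.
\]
The same lemma gives $\log|\psi_j(u)|=\log|\psi_j(x)|-T^x(u,x)+T^x(x,x)$. Since $x$ is a center, $|\log|\psi_j(x)||\le C\log(2+|x|)$. Eq.~\eqref{efshape} follows. \qed

\section{Proof of Theorem \ref{range}}\label{secrange}

The theorem reduces to a statement at fixed energy.

\begin{proposition}\label{converse}
Assume \eqref{M}, and let $E$ be almost surely regular for $H$. If $G(0,\cdot\,;E)$ decays exponentially with positive probability, then $E\in\cE$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{range}]
Eigenfunctions with energy in $\cE$ decay exponentially by eq.~\eqref{decay}, as $\cE$ is a countable union of compact intervals. For the converse, let $f_x=\infty$ if $E\notin\cE$ and $G(\cdot,x;E)$ decays exponentially, and let $f_x=0$ otherwise. By Proposition~\ref{converse}, $\E f_x=0$ for almost every $E$. Apply Lemma~\ref{transfer} on $[-n,n]$ for each $n$. It shows that every eigenfunction with energy outside $\cE$ is a nonzero multiple of a function that does not decay exponentially.
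\end{proof}

\begin{proof}[Proof of Proposition~\ref{converse}]
\emph{Step 1: a non-random rate.} Let $c_x=\liminf_{v\to\infty}T(x,v)/|v|$. By eq.~\eqref{tri} and the Borel--Cantelli lemma, almost surely
\[
T(x,v)\le T(x,y)+T(y,v)+(d+1)\log|v|
\]
for all but finitely many $v$. So $c_x$ does not depend on $x$. By ergodicity it is almost surely constant, and by hypothesis it is positive. Hence there is $c>0$ such that
\begin{equation}\label{onept}
\P\big(T(x,v)\ge cR\text{ for all }v\text{ with }|v-x|\ge R\big)\to1\quad\text{as }R\to\infty.
\end{equation}
This probability is the same for every $x$.

\emph{Step 2: many starting points.} Fix $0<\epsilon<1/d$, and choose $n$ with $2^n\le\epsilon R<2^{n+1}$. For $u\in B_R$, let $u_k$ be obtained by rounding each coordinate down to a multiple of $2^k$. For $k<n$, the pair $(u_k,u_{k+1})$ takes at most $C(R/2^k)^d$ values. Lemma~\ref{moments} with $p=2d$ therefore gives
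\[
\E\max_{u\in B_R}\sum_{k<n}|T(u_k,u_{k+1})|\le C\sum_{k<n}2^k(R/2^k)^{1/2}\le C\sqrt\epsilon\,R.
\]
So the maximum is at most $cR/2$ outside an event of probability $C\sqrt\epsilon$.

With probability tending to one, $\log Z\le\log^2R$ for all triples in $B_{4R}$. Also with probability tending to one, the event in eq.~\eqref{onept} holds at each of the at most $C\epsilon^{-d}$ points $u_n\in B_{2R}$. On these three events, for $u\in B_R$ and $3R\le|v|\le3R+1$,
\[
cR\le T(u_n,v)\le cR/2+T(u,v)+n\log^2R.
\]
Let $R\to\infty$ and then $\epsilon\to0$. We conclude that, with probability tending to one, $|G(u,v)|\le\e^{-cR/3}$ for all such $u,v$.

\emph{Step 3: polynomial probability bounds.} Fix $\theta>5d$. Call $x$ \emph{$R$-good} if $|G_{B_{3R}(x)}(u,v)|\le R^{-\theta}$ whenever $u\in B_R(x)$ and $|v-x|=3R$. Let $p(R)$ be the probability that $0$ is not $R$-good. For $B=B_{3R}$,
\[
|G_B(u,v)|\le|G(u,v)|+C\|G_B\|\sum_{|w|=3R+1}|G(u,w)|.
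\]
Step 2 and the Wegner estimate thus give $p(R)\to0$. We claim that, for large $R$,
\begin{equation}\label{msa}
p(100R)\le Cp(R)^2+CR^{d-\theta}.
\end{equation}

Let $\Lambda=B_{300R}$, $r_1=150R$ and $r_2=250R$. Cover $\Lambda$ by a bounded number of balls of radius $R$. Let $\mathcal A_i$ be the event that one of their centers $x$ with $||x|-r_i|\le20R$ is not $R$-good. The events $\mathcal A_1,\mathcal A_2$ are independent, and each has probability at most $Cp(R)$. Outside an event whose probability is bounded by the right side of eq.~\eqref{msa}, some $\mathcal A_i$ fails and the norms of $G_\Lambda$, $G_{B_{r_1}}$, $G_{B_{r_2}}$ are at most $R^\theta$.

In that case let $\phi=G_\Lambda(\cdot,v)$ with $|v|=300R$. If $x$ is one of the good centers and $u\in B_R(x)$, then
\[
|\phi(u)|\le CR^{d-\theta}\max_{|w-x|=3R+1}|\phi(w)|.
\]
Starting from $|u|=r_i+1$, we can apply this four times, since each step has length at most $4R+1$. Thus $|\phi|\le CR^{4d-3\theta}$ on that sphere. Solving the equation in $B_{r_i}$ gives $|\phi|\le CR^{5d-2\theta}\le(100R)^{-\theta}$ on $B_{100R}$. This proves eq.~\eqref{msa}.

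Since $p(R)\to0$, the first term in eq.~\eqref{msa} is eventually at most $\frac12 100^{d-\theta}p(R)$. Iteration gives $p(R)\le C_\theta R^{d-\theta}$ along $R=100^k$.

\emph{Step 4: fractional moments.} Let $s=\frac13\min(\kappa,\frac14)$ and
\[
\alpha_R(z)=\max_{|v|=3R}\big(\E|G_{B_{3R}}(0,v;z)|^{3s}\big)^{1/3}.
\]
By the Cauchy--Schwarz inequality and the a priori bound, $\alpha_R(E)^3\le R^{-3s\theta}+Cp(R)^{1/2}$. Taking $\theta$ large, we get $R^{2d}\alpha_R(E)\to0$ along $R=100^k$. For fixed $R$, $\alpha_R(z)\to\alpha_R(E)$ as $z\to E$, by uniform integrability.

Let $z\in\C^+$ with $|z-E|\le1$, and let $|x-y|>3R+2$. Put $B=B_{3R}(x)$ and $B^+=B_{3R+1}(x)$. Let $\tilde V$ be the potential resampled independently in $B^+$, and $\tilde G$ its Green's function. Then
\begin{align*}
G(x,y)&=-\gamma\sum_{v\in B,\,v'\notin B,\,v\sim v'}G_B(x,v)G(v',y),\\
G(v',y)&=\tilde G(v',y)+\sum_{w\in B^+}G(v',w)(\tilde V_w-V_w)\tilde G(w,y).
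\end{align*}
The equation for $\tilde G(\cdot,y)$ bounds $|\tilde V_w\tilde G(w,y)|$ by $C\sum_{w'\in B_1(w)}|\tilde G(w',y)|$. So $|G(x,y)|$ is bounded by a sum of at most $CR^{2d}$ terms
\[
C\,|G_B(x,v)|\,(1+|G(v',w)|)\,(1+|V_w|)\,|\tilde G(w',y)|,\qquad v',w\in B^+.
\]
The last factor does not depend on the values of $V$ in $B^+$. Take $s$th powers and average over those values first. H\"older's inequality, the a priori bound and \eqref{M} give
\[
\E|G(x,y;z)|^s\le CR^{2d}\alpha_R(z)\max_{|w'-x|\le3R+2}\E|G(w',y;z)|^s.
\]
For a suitable $R$, the prefactor is at most $\frac12$ for all $z$ near $E$. Iteration and the a priori bound yield eq.~\eqref{FM}.
\end{proof}

\appendix

\section{Weak hopping and dimension one}

We assume \eqref{M} throughout. For small $|\gamma|$, Theorem 6.3 of ref.~\onlinecite{AW} gives $\E|G(0,x;z)|^{1/2}\le C(C|\gamma|^{1/2})^{|x|}$, with $C$ independent of $\gamma$. Hence $\cL_E(x)\ge|x|(\log|\gamma|^{-1}-C)$. For a unit lattice vector $e$, eq.~\eqref{nn} gives $\cL_E(e)\le M(e)\le\log|\gamma|^{-1}+C$. Since $\cL_E$ is a norm, it follows that
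\[
\cL_E(x)=|x|\big(\log|\gamma|^{-1}+O(1)\big)\quad\text{as }\gamma\to0,
\]
uniformly for $E\in I$.

\begin{proposition}\label{oned}
Let $d=1$. Then $\cL_E(1)$ is the Lyapunov exponent of the transfer matrices. If the density of states $\E m_0(I)$ of $H$ in $I$ is positive and $0<\chi<1/2$, then almost surely
\[
|\log\tau_j-2\cL_{E_j}(x_j)|>|x_j|^\chi\quad\text{for infinitely many }j.
\]
\end{proposition}

\begin{proof}
Fix $E\in I$ and $x>0$, and let $A_n$ be the transfer matrix at site $n$. The product $A_{x-1}\cdots A_0$ maps $(G(0,x),G(-1,x))$ to $(G(x,x),G(x-1,x))$. The direction $v$ of the first vector is that of the solution which is square summable at $-\infty$. It depends only on $(V_n)_{n<0}$. By eq.~\eqref{tri} and Lemma~\ref{moments},
\[
T(0,x)-\log\|A_{x-1}\cdots A_0v\|
\]
is bounded in probability when $\|v\|=1$.

The matrices $A_n\in SL_2(\R)$ generate a strongly irreducible, noncompact group and have a finite power moment. For such matrices, Le Page's central limit theorem (ref.~\onlinecite{BL}, Part A, Chapter V) states that $\log\|A_{x-1}\cdots A_0v\|$, centered by $x$ times the Lyapunov exponent and divided by $\sqrt x$, converges in law to a nondegenerate Gaussian. This identifies $\cL_E(1)$.

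Choose $\chi<\chi'<1/2$, and let $f_x$ be the indicator of $|T(0,x)-T(x,x)-\cL_E(x)|\le x^{\chi'}$. The central limit theorem gives $\E f_x\to0$ for each $E$. By eq.~\eqref{avg} and dominated convergence,
\[
S_x=\sum_j|\psi_j(x)|^2f_x(E_j,V^x)\quad\text{satisfies}\quad\E S_x\to0.
\]
As in Lemma~\ref{transfer}, almost surely $T^x(0,x)-T^x(x,x)=-\log|\psi_j(0)/\psi_j(x)|$ at $E=E_j$ whenever $\psi_j(x)\neq0$.

Consider the event that the asserted inequality holds for only finitely many $j$. For large $x$, any $j$ with $|\psi_j(x)|\ge x^{-2}$ has $|x_j-x|\le C_\omega\log x$ by eq.~\eqref{decay}. On this event eq.~\eqref{taupsi} then gives $f_x(E_j,V^x)=1$. The remaining $j$ contribute $o(1)$ to $m_x(I)=\sum_j|\psi_j(x)|^2$. Indeed, at most $Cx^3$ of them have $|x_j|\le2x$, and the rest are controlled by eq.~\eqref{decay}. Thus $S_x\ge m_x(I)-o(1)$.

By the ergodic theorem, the Ces\`aro means of $m_x(I)$ tend to $\E m_0(I)>0$. By Fatou's lemma, those of $S_x$ almost surely have lower limit zero. So the event has probability zero.
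\end{proof}

\end{document}
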